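\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\load}{\operatorname{load}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Distributed Capacity Maximization with Power Control]{Fast Distributed Capacity Maximization and Scheduling with Power Control in Wireless Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study distributed algorithms for the SINR model with arbitrary power control. We show that links which can only sense whether the channel is busy can find a feasible set, together with its powers, whose expected weight is within a \emph{constant} factor of the maximum. The number of rounds is polylogarithmic in the number $n$ of links, the ratio $\Delta$ of their lengths and the ratio of their weights. In the same time they can attain a constant fraction of \emph{any} rate vector in the capacity region. They can also build a schedule of $O(\chi+\log n\log\log n)$ slots, where $\chi$ is the optimum, with polylogarithmically many rounds per slot. The protocols come from a two-action game in which all no-regret play is within a constant factor of the optimum. These results hold in every metric space and for every path-loss exponent. The game of \'Asgeirsson and Mitra loses a factor $\log\Delta$, is unweighted, and takes polynomially many rounds. We prove that polynomially many rounds are unavoidable with the success/failure feedback used there.
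\end{abstract}

\maketitle

\section{Introduction}
A wireless network must decide which of its links transmit together, and at what powers. In the physical or SINR model, whose worst-case study began with Moscibroda and Wattenhofer \cite{MW}, this gives three basic problems. The \emph{weighted capacity} problem asks for the heaviest set of links that can share one slot. The \emph{rate} problem asks to serve each link at a prescribed frequency, whenever this is possible. The \emph{scheduling} problem asks to serve all links in few slots. In practice the links have to solve these problems themselves, without knowing where the other links are.

Andrews and Dinitz \cite{AD} and Dinitz \cite{D} treated unweighted capacity as a game played by no-regret learners. \'Asgeirsson and Mitra \cite{AM}, whose paper is our starting point, proved that in any metric space this game gives a constant approximation for uniform power. Against the optimum with power control it gives an $O(\log\Delta)$ approximation. Their bound on the convergence time is polynomial in $n$. Using carrier sensing, Pei and Vullikanti \cite{PV} obtained a constant approximation in polylogarithmically many rounds, for unweighted links with uniform power in the plane. Neither approach can match the optimum with power control. Uniform power loses a factor $\Omega(\log\Delta)$ \cite{MW}, and the best rule that sets power by length loses $\Theta(\log\log\Delta)$ \cite{H,HHMW}.

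For the other two problems, the known distributed algorithms also set power by length. Scheduling has an $O(\log n)$ approximation relative to the optimum for the same powers \cite{KV,HM}, and a constant approximation up to an additive $O(\log^2n)$ for linear power \cite{FKV}. Stable protocols attain an inverse polylogarithmic fraction of the capacity region \cite{AHM,Kdyn}, or a constant fraction of the smaller region of linear power \cite{Kdyn}.

With power control, even the centralized bounds are not constant. Kesselheim \cite{K11,K12} gave a constant approximation for unweighted capacity, which implies $O(\log n)$ approximations for weighted capacity and scheduling. Halld\'orsson and Tonoyan \cite{HT} improved both to $O(\log^*\Delta)$ in doubling metrics whose dimension is below the path-loss exponent. To our knowledge these are the best published ratios.

We obtain constant factors by distributed protocols, in every metric, with an additive term in the case of scheduling. The main idea is to replace affectance, which depends on the powers, by a symmetric cost that depends on the \emph{weights} of the two links. We show that a set of small cost can always be given feasible powers, that such a set cannot block much of the optimum, and that costs can be measured over the channel. When the problem comes without weights, the links learn suitable ones.

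\section{Communication Model and Results}
The set $L$ consists of $n\ge2$ links. Link $v$ has a sender $s_v$ and a receiver $r_v$, and these $2n$ endpoints are distinct points of a metric space. We write $d_{uv}=d(s_u,r_v)$ and $\ell_v=d_{vv}\in[1,\Delta]$. Fix $\alpha>0$, $\beta\ge1$ and a noise level $N\ge0$. A set $S$ is \emph{feasible} if there are positive powers $P_v$ with
\begin{equation}\label{sinr}
\frac{P_v}{\ell_v^\alpha}\ \ge\ \beta\Big(N+\sum_{u\in S\setminus\{v\}}\frac{P_u}{d_{uv}^\alpha}\Big)\qquad\text{for all }v\in S.
\end{equation}
Links have weights $w_v\in[1,W]$, and $OPT$ is the largest weight of a feasible set. The \emph{capacity region} $\mathcal R$ is the convex hull of the indicator vectors $\one_S$ of the feasible sets. The least number of feasible sets covering $L$ is $\chi$. Put $\Lambda=\log(2n\Delta W)$, with logarithms to base 2. Constants, including those hidden in $\lesssim$ and $\asymp$, depend only on $\alpha$ and $\beta$.

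Let $\rho_v$ be $\ell_v$ rounded up to a power of two. Links with the same $\rho$ form a \emph{length class}. Let $\delta(u,v)$ be the least distance between an endpoint of $u$ and an endpoint of $v$, so that
\begin{equation}\label{tri}
\delta(z,v)\le\delta(z,u)+\ell_u+\delta(u,v).
\end{equation}
With $\gamma=\alpha/2$ and $\delta=\delta(u,v)$, define two symmetric matrices with unit diagonal:
\[
F(u,v)=\frac{(\rho_u\rho_v)^\gamma}{\max(\delta,\rho_u,\rho_v)^\alpha},\qquad
M(u,v)=\Big(\frac{\rho_u\rho_v}{\max(\delta,\rho_u)\max(\delta,\rho_v)}\Big)^{\gamma}.
\]
We have $F\le M\le1$ entrywise. The two entries agree if $\rho_u=\rho_v$ or $\delta\ge\max(\rho_u,\rho_v)$.

\begin{defn}
Let $h_v=\sqrt{w_v}$. The \emph{cost} $c$ is the symmetric function with $c(v,v)=0$ and, for $u\neq v$,
\[
c(u,v)=\begin{cases}h_uh_vF(u,v)&\text{if }\rho_u=\rho_v,\\
h_uh_vF(u,v)+\min\{w_u,\ h_uh_vM(u,v)\}&\text{if }\rho_u<\rho_v.\end{cases}
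\]
For $x\in[0,1]^L$ let
\[
\load_v(x)=\sum_u\frac{x_uc(u,v)}{w_v},\qquad
\load^-_v(x)=\sum_{u:\,\rho_u\le\rho_v}\frac{x_uc(u,v)}{w_v},\qquad
Q(x)=\sum_{u,v}x_ux_vc(u,v).
\]
\end{defn}
Note that $c(u,v)\le2h_uh_vM(u,v)\le2\sqrt W\,w_v$.

\subsection{A note about the model}
Time passes in synchronous rounds. In each round a link either transmits, from one or both endpoints and at a power of its choice, or listens. A listening endpoint learns one bit: whether the total power it receives, noise excluded, is at least $1$. Links decode no messages from each other. A link knows its own length and input, the parameters $\alpha,\beta,N$, and the bounds $n,\Delta,W$. Its two endpoints act as one player, sharing their random bits and their sensed bits.

This differs from \cite{AM} in two ways. First, we use carrier sensing and let receivers transmit. Theorem~\ref{thm:lower} shows that success/failure feedback cannot give our running time, even if receivers may transmit. Second, as in \cite{K11,HT}, there is no fixed cap on power. The powers we use are at most $(1+N)(n\Delta W)^{O(1)}$.

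\subsection{Results}
\subsubsection{What the rounds pay for}
The rounds counted below carry only control signals. Their outcome is a set of links and powers that can then carry data for as long as desired. As in \cite{AM}, the overhead is amortized when communication is sustained. ``With high probability'' means with probability $1-n^{-b}$ for any chosen constant $b$.

\begin{theorem}\label{thm:main}
In every metric space and for every $\alpha>0$, there are distributed protocols with the following guarantees. Each link of an output set computes its own power, and \eqref{sinr} holds with high probability.
\begin{enumerate}
\item[(a)] In $O(\Lambda^4)$ rounds the links find a set $S$ with $\Ex\,w(S)=\Omega(OPT)$.
\item[(b)] Suppose each link knows its own coordinate $x_v\ge1/W$ of a vector $x\in\mathcal R$. After $O(\Lambda^4)$ rounds of preparation, the links can draw independent sets $S$, in $O(\Lambda^3)$ rounds each, with $\Pr(v\in S)=\Omega(x_v)$ for every $v$.
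\item[(c)] With high probability the links partition themselves into $O(\chi+\log n\log\log n)$ slots, using $O(\log^4(n\Delta))$ rounds per slot. They need not know $\chi$.
\end{enumerate}
\end{theorem}

Part (a) computes an approximate equilibrium of a \emph{bidding game}, defined in the next section. That game also keeps the black-box property of \cite{D,AM}: any no-regret learners will do.

\begin{theorem}\label{thm:game}
Suppose that after $T$ plays of the bidding game every link has regret at most $1/(16n\sqrt W)$. Then the average weight of the winners is $\Omega(OPT)$. In each play, $O(\Lambda^3)$ rounds suffice to determine the winners and to extract a feasible set with a constant fraction of their weight in expectation.
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $\alpha>1$. Suppose links may transmit in either direction at any power, but learn only whether their own transmissions succeed. For every protocol and every $T$, there are $n$ links of unit length and weight in the plane for which the expected number of successes in round $T$ is at most $8$, although $\Omega(\log n/\log(2T\log n))$ links are feasible under uniform power. Thus a constant approximation needs $n^{\Omega(1)}$ rounds.
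\end{theorem}

\section{Game theoretic basics}
In each play, a link either \emph{bids} or abstains. Let $X$ be the set of bidders. Every link $v$, bidder or not, is then labelled \emph{quiet} or \emph{loud}. It must be quiet if $\load^-_v(\one_X)\le1$ and loud if $\load^-_v(\one_X)\ge64$. In between, the label is arbitrary. This load does not depend on the action of $v$.

A quiet bidder is a \emph{winner} and has utility $1$. A loud bidder has utility $-1$, and an abstainer has utility $0$. These are the utilities of \cite{AD,D,AM}, with our load in place of physical success.

The \emph{regret} of a link is the average utility that the better of its two fixed actions would have earned against the realized labels, minus its actual average utility. There are algorithms with regret $O(\sqrt{\log(T/p)/T})$ with probability $1-p$ \cite{ACFS}. The first step of the analysis follows \cite{D,AM}.

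\begin{lemma}\label{lem:regret}
Let $x_v$ be the fraction of plays that $v$ wins. If all regrets are at most $\xi=1/(16n\sqrt W)$, then $x_v+4\load^-_v(x)\ge\frac12$ for every $v$.
\end{lemma}
\begin{proof}
Let $q_v$ and $f_v$ be the fractions of plays in which $v$ bids and is loud, respectively. Its average utility is $2x_v-q_v\le x_v$. Comparing with the two fixed actions gives $q_v\le2x_v+\xi$ and $1-2f_v\le x_v+\xi$. By Markov's inequality,
\[
f_v\le\load^-_v(q)\le2\load^-_v(x)+2\xi n\sqrt W.
\]
Hence $x_v+4\load_v^-(x)\ge1-\xi-\frac14\ge\frac12$.
\end{proof}

It remains to bound the load that winners can place on an optimal set.

\section{Derivation of Results}
We begin with a property of feasible sets. It rests on the fact that the product of two opposite affectances does not depend on the powers \cite{H}, and is an instance of geometric symmetrization \cite{S}. Write $M_O$ for the restriction of $M$ to a set $O$.

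\begin{lemma}\label{lem:norm}
If $O$ is feasible, the spectral norm of $M_O$ is at most $\kappa=1+5^\alpha$.
\end{lemma}
\begin{proof}
Take feasible powers and put $a_{uv}=P_u\ell_v^\alpha/(P_vd_{uv}^\alpha)$, so that $\sum_{u\ne v}a_{uv}\le1$. Let $u\neq v$ and $\rho_u\le\rho_v$. One of $d_{uv},d_{vu}$ is at most $\delta+\ell_u$, and the other is at most $\delta+\ell_u+\ell_v$. So $d_{uv}d_{vu}\le6\max(\delta,\rho_u)\max(\delta,\rho_v)$, and
\[
M(u,v)\le\Big(\frac{24\,\ell_u\ell_v}{d_{uv}d_{vu}}\Big)^\gamma\le5^\alpha\sqrt{a_{uv}a_{vu}}.
\]
For any real vector $f$ we have
$\sum_{u\ne v}|f_uf_v|\sqrt{a_{uv}a_{vu}}\le\frac12\sum_{u\ne v}(f_v^2a_{uv}+f_u^2a_{vu})\le\|f\|^2$.
\end{proof}

Here is the main technical lemma. Its constant does not depend on the weights.

\begin{lemma}\label{lem:main}
For all positive weights, every feasible set $O$ and every $x\in[0,1]^L$,
\[
\sum_{v\in O}w_v\load^-_v(x)\ \lesssim\ w\cdot x+\sqrt{w(O)\,\big(w\cdot x+Q(x)\big)}.
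\]
\end{lemma}
\begin{proof}
Fix $u\in L$ and let $O_u=\{v\in O:\rho_v>\rho_u,\ \delta(u,v)<\rho_v\}$. Any other $v\in O$ with $\rho_v\ge\rho_u$ has $M(u,v)=F(u,v)$, and so $c(u,v)\le2h_uh_vF(u,v)$.

Suppose $O_u$ is nonempty, and let $z\in O_u$ have the least $\rho$. This link will stand in for $u$, much as the nearest link does in \cite{AM}. For $v\in O_u$ put $m=\max(\rho_z,\delta(u,v))\le\rho_v$. By \eqref{tri}, $\delta(z,v)\le3m$, and therefore
\[
M(z,v)\ge3^{-\alpha}(\rho_z/m)^\gamma .
\]
If $m=\rho_z$, then $M(z,v)\ge3^{-\alpha}$. Lemma~\ref{lem:norm} gives $\sum_{v\in O}M(z,v)^2\le\kappa^2$, so there are at most $9^\alpha\kappa^2$ such links $v$. For these we bound the minimum in $c(u,v)$ by $w_u$. The other $v\in O_u$ have $m=\delta(u,v)$, and for them
\[
M(u,v)=(\rho_u/m)^\gamma=F(u,z)(\rho_z/m)^\gamma\le3^\alpha F(u,z)M(z,v).
\]
Let $g=(2I+3^\alpha M_O)\,h|_O$, extended by zero outside $O$. We have shown that
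\[
\sum_{v\in O:\,\rho_v\ge\rho_u}c(u,v)\le9^\alpha\kappa^2w_u+h_u(Fg)_u .
\]
Multiply by $x_u$ and sum over $u$. With $f_u=x_uh_u$, the left side of the lemma is at most $9^\alpha\kappa^2\,w\cdot x+\langle f,Fg\rangle$. Now $\langle f,Ff\rangle\le w\cdot x+Q(x)$, and $\langle g,Fg\rangle\le\kappa\|g\|^2\lesssim w(O)$. Lemma~\ref{lem:cs}, proved next, finishes the argument.
\end{proof}

We do not need $F$ to be positive semidefinite. On nonnegative vectors, a ball-counting argument of a kind familiar in potential theory gives a substitute.

\begin{lemma}\label{lem:cs}
For $f,g\ge0$ we have $\langle f,Fg\rangle\le2\cdot6^\alpha\sqrt{\langle f,Ff\rangle\langle g,Fg\rangle}$.
\end{lemma}
\begin{proof}
The function $e(u,v)=\max(d(s_u,s_v),\rho_u,\rho_v)$ obeys the triangle inequality. It lies between $\max(\delta,\rho_u,\rho_v)$ and three times that value. Put $\mu(u)=f_u\rho_u^\gamma$, $\nu(u)=g_u\rho_u^\gamma$ and $B(u,R)=\{v:e(u,v)\le R\}$. We claim that
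\begin{equation}\label{balls}
(\mu\times\nu)\{e\le R\}\le(\mu\times\mu)\{e\le2R\}+(\nu\times\nu)\{e\le2R\}.
\end{equation}
The pairs $(u,v)$ counted on the left with $\nu(B(u,R))\le\mu(B(u,2R))$ have total mass at most the first term. Every other pair counted on the left satisfies
\[
\mu(B(v,R))\le\mu(B(u,2R))<\nu(B(u,R))\le\nu(B(v,2R)).
\]
Summing over $v$ shows that these pairs have mass at most the second term.

Integrating \eqref{balls} against $\alpha R^{-\alpha-1}dR$ gives $\langle f,Fg\rangle\le6^\alpha(\langle f,Ff\rangle+\langle g,Fg\rangle)$. Replace $(f,g)$ by $(tf,g/t)$ and optimize over $t>0$.
\end{proof}

The main lemma has a second consequence, which we need for rates and schedules.

\begin{corollary}\label{cor:region}
There is a constant $A\ge1$ such that $Q(x)\le A\,w\cdot x$ for all $x\in\mathcal R$ and all positive weights.
\end{corollary}
\begin{proof}
A feasible set $O$ has $Q(\one_O)\le2\kappa\,w(O)$ by Lemma~\ref{lem:norm}. For feasible $O$ and $O'$, apply Lemma~\ref{lem:main} to $(O,\one_{O'})$ and to $(O',\one_O)$. This gives $\sum_{u\in O',v\in O}c(u,v)\lesssim w(O)+w(O')$. Now take $O$ and $O'$ independent with marginals $x$, and take expectations.
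\end{proof}

\subsection{From small load to feasible powers}
We next prove a converse to Lemma~\ref{lem:norm}. It plays the role that Kesselheim's sufficient condition \cite{K11} plays in \cite{HT}.

\begin{lemma}\label{lem:suff}
There is a constant $\varepsilon\in(0,1)$ with the following property. If $\load_v(\one_S)\le\varepsilon$ for all $v\in S$, then there are powers under which the interference at each receiver of $S$ is at most $1/(32\beta)$ times its signal. If the weights lie in $[1,W']$, these signals differ by a factor of at most $(2\Delta W')^{O(1)}$.
\end{lemma}
\begin{proof}
All links in this proof belong to $S$. Since $c(u,v)\le\varepsilon w_u<w_u$, the minimum in the definition of $c$ is always attained by its second term. So $c(u,v)\ge h_uh_vM(u,v)$ for $u\ne v$. With $M_0=M_S-I$ this gives
\begin{equation}\label{perron}
M_0h\le\varepsilon h .
\end{equation}
Applying this at the lighter of two links shows that $M(u,v)\le\varepsilon$. If $\rho_u\le\rho_v$, then $M(u,v)\ge(\rho_u/\max(\delta,\rho_u))^\alpha$. Taking $\varepsilon\le100^{-\alpha}$, we obtain
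\begin{equation}\label{sep}
\delta(u,v)\ge100\min(\rho_u,\rho_v)\qquad(u\ne v).
\end{equation}
Call $z\ne u$ an \emph{ancestor} of $u$ if $\delta(u,z)<\rho_z$. By \eqref{sep}, this implies $\rho_z>100\rho_u$. A link should raise its power near the sender of an ancestor and lower it near the receiver. Accordingly, with $\ln^+=\max(\ln,0)$, define
\[
\psi_z(p)=\ln^+\frac{\rho_z}{d(p,s_z)}-\ln^+\frac{\rho_z}{d(p,r_z)},\qquad
t_u=\exp\Big(\gamma\sum_{z\ne u}\psi_z(s_u)\Big),\qquad P_u=h_ut_u\rho_u^\gamma .
\]
Only ancestors of $u$ contribute to $t_u$, and $|\psi_z(s_u)|\le\ln(\rho_z/\delta(u,z))$ for each of them. If $z,z'$ are distinct ancestors with $\rho_z\le\rho_{z'}$, then \eqref{tri} and \eqref{sep} give $\delta(u,z')>\rho_z$. The intervals $[\delta(u,z),\rho_z]\subseteq[1,2\Delta]$ are thus disjoint, and $t_u^{\pm1}\le(2\Delta)^\gamma$. This proves the assertion about the range of the signals.

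\smallskip\noindent\emph{Claim 1. If $d(p,p')\le R$, then $\sum|\psi_z(p)-\psi_z(p')|\le4$, where the sum is over the links $z$ whose endpoints are both at distance at least $2R$ from $p$.}

Let $d_z\ge2R$ be the distance from $p$ to the nearer endpoint of $z$. The term of $z$ is at most $2R/(d_z-R)\le4R/d_z$. It vanishes unless $d_z<\rho_z+R$, which forces $d_z<2\rho_z$. Two links with nonzero terms and with $d_z,d_{z'}$ in the same interval $[2^iR,2^{i+1}R)$ would have $\delta(z,z')<8\min(\rho_z,\rho_{z'})$, contrary to \eqref{sep}. So the sum is at most $\sum_{i\ge1}4/2^i=4$.

\smallskip\noindent\emph{Claim 2. Let $u\ne z$, $\rho_u\le\rho_z$ and $\delta(u,z)\le10\rho_z$. Suppose $u$ has no ancestor $z'$ with $\rho_{z'}<\rho_z$. Put $a=d(s_u,s_z)$ and $b=d(s_u,r_z)$. Then}
\begin{equation}\label{parent}
\frac{t_u}{t_z}\asymp\Big(\frac ba\Big)^\gamma,\qquad
\Big(\frac{\rho_u\rho_z}{ab}\Big)^\gamma\lesssim M(u,z),\qquad
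\Big(\frac{t_u}{t_z}\Big)^{\pm1}\Big(\frac{\rho_u}{\rho_z}\Big)^\gamma\lesssim M(u,z).
\end{equation}

We have $a,b\le12\rho_z$, so $\exp\psi_z(s_u)\asymp b/a$. The link $u$ is not an ancestor of $z$, and links with $\rho<\rho_z$ are ancestors of neither. All remaining links are at distance at least $100\rho_z$ from $s_z$. Claim 1 with $p=s_z$, $p'=s_u$ and $R=12\rho_z$ now gives the first estimate. The second follows from $\min(a,b)\ge\delta(u,z)\ge\rho_u$ and $\max(a,b)\ge\max(\delta(u,z),\ell_z/2)$. The third follows from the first two and $a,b\le12\rho_z$.

\smallskip
For $u\ne v$ put $H(u,v)=(t_u/t_v)(\rho_u\rho_v)^\gamma/d_{uv}^\alpha$. We show that, for some constant $C_0$ independent of $\varepsilon$,
\begin{equation}\label{paths}
H(u,v)\le\sum_{m\ge1}(C_0M_0)^m(u,v).
\end{equation}
Write $D=d_{uv}$. There are four cases.

\emph{Case 1: $u$ has an ancestor with $\rho\le D/10$.} Let $z$ be its ancestor of least $\rho$. Then $z\ne v$, since $z=v$ would give $D<3\rho_z$. Also $d_{zv}\le D+3\rho_z\le2D$. By \eqref{parent}, $H(u,v)\lesssim M(u,z)H(z,v)$.

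\emph{Case 2: $v$ has an ancestor with $\rho\le D/10$.} In the same way, its ancestor $z$ of least $\rho$ differs from $u$ and has $d_{uz}\le2D$. So $H(u,v)\lesssim H(u,z)M(z,v)$.

In the remaining cases, all ancestors of $u$ and of $v$ have $\rho>D/10$.

\emph{Case 3: $\max(\rho_u,\rho_v)>D/10$.} Write $\{u,v\}=\{y,z\}$ with $\rho_y\le\rho_z$. An ancestor $z'$ of $y$ with $\rho_{z'}<\rho_z$ would have $\delta(z',z)\le2\rho_{z'}+D<12\rho_{z'}$, contrary to \eqref{sep}. So Claim 2 applies to $y$ and $z$. If $y=u$, then $D=b$ and $t_u/t_v\asymp(b/a)^\gamma$. If $y=v$, then $a\le D+\ell_v\le2D$ and $t_u/t_v\asymp(a/b)^\gamma$. Either way, $H(u,v)\lesssim(\rho_u\rho_v/(ab))^\gamma\lesssim M(u,v)$.

\emph{Case 4: $\rho_u,\rho_v\le D/10$.} Neither link is an ancestor of the other. Apply Claim 1 with $p=s_u$, $p'=s_v$ and $R=2D$. Up to a constant factor, $t_u/t_v$ is determined by those ancestors of $u$ or $v$ that have an endpoint within $4D$ of $s_u$. By \eqref{sep} there is at most one. If there is none, then $H(u,v)\lesssim(\rho_u\rho_v)^\gamma/D^\alpha\le M(u,v)$. If there is one, call it $z$. Both $\delta(u,z)$ and $\delta(v,z)$ are at most $5D<50\rho_z$, and
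\[
\psi_z(s_u)-\psi_z(s_v)\le\ln^+\frac{d(s_v,s_z)}{d(s_u,s_z)}+\ln^+\frac{d(s_u,r_z)}{d(s_v,r_z)}
\le\ln\frac{7D}{\delta(u,z)}+\ln\frac{7D}{\delta(v,z)}.
\]
Hence $H(u,v)\lesssim(\rho_u/\delta(u,z))^\gamma(\rho_v/\delta(v,z))^\gamma\lesssim M(u,z)M(z,v)$.

Cases 1 and 2 pass to a pair with a larger value of $\rho_u+\rho_v$, so \eqref{paths} follows by downward induction on this sum. By \eqref{perron} and \eqref{paths}, the ratio of interference to signal at $r_v$ is at most
\[
\sum_{u\ne v}\frac{h_u}{h_v}H(u,v)\le\sum_{m\ge1}(C_0\varepsilon)^m .
\]
This is at most $1/(32\beta)$ when $\varepsilon$ is small enough.
\end{proof}

\subsection{Measuring load and setting powers}
From now on the weights are powers of two, at most $(nW)^{O(1)}$. Rounding the input weights loses a factor of at most $2$.

\begin{lemma}\label{lem:test}
Let $\theta>0$ be a constant, and let each link $u$ hold a value $x_u\in[0,1]$. There is a procedure $\mathrm{Test}(x,\theta)$, taking $O(\Lambda^3)$ rounds, that tells each link $v$ ``quiet'' if $\load_v(x)\le\theta$ and ``loud'' if $\load_v(x)\ge64\theta$. It errs with probability at most $2^{-b\Lambda}$, for any chosen constant $b$. It takes $O(\Lambda^2)$ rounds if only one length class needs answers. The same holds for $\load^-$.
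\end{lemma}
\begin{proof}
We treat in turn the $O(\Lambda^2)$ possible \emph{types} $(\rho_v,w_v)$ of the link that is to be answered. Fix a type. For a link $u$ and another link $v$ of that type, put $\zeta=\zeta_u=\delta(u,v)^{-\alpha}$. Let $\rho_-\le\rho_+$ be their two rounded lengths. Then
\[
F(u,v)=(\rho_-\rho_+)^\gamma\min(\zeta,\rho_+^{-\alpha}),\qquad
M(u,v)=\min\big(1,\ \rho_-^\gamma\sqrt\zeta,\ (\rho_-\rho_+)^\gamma\zeta\big).
\]
So $\varphi_u(\zeta)=\min\{1,x_uc(u,v)/(8\theta w_v)\}$ is a concave nondecreasing function of $\zeta$, linear near $0$, and $u$ knows this function.

Let $\mu$ be the measure on $(0,\infty)$ for which $\mu((t,\infty))$ is the right derivative of $\varphi_u$ at $t$. Then $\varphi_u(\zeta)=\int\min(1,\zeta/t)\,t\,d\mu(t)$ and $\int t\,d\mu(t)\le1$. Let $u$ draw $t$ from the measure $t\,d\mu(t)$ and set $\pi_u=1/t$, with $\pi_u=0$ for the remaining probability. Then
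\[
\Ex\min(1,\pi_u\zeta)=\varphi_u(\zeta)\qquad\text{for every }\zeta.
\]
The linear piece of $\varphi_u$ has length at least $(n\Delta W)^{-O(1)}$, so $\pi_u\le(n\Delta W)^{O(1)}$.

In one round, each link independently listens at both endpoints with probability $\frac12$. Otherwise it draws $\pi_u$ and transmits from both endpoints with power $2\pi_u$. Condition on $v$ listening, and let $Y=\sum\min(1,\pi_u\zeta_u)$, summed over the transmitting links. This is a sum of independent $[0,1]$ variables, with mean $m=\frac12\sum_{u\ne v}\varphi_u(\zeta_u)$. If $Y\ge1$, some endpoint of $v$ senses a busy channel. If some endpoint does, then $Y\ge\frac14$.

If $\load_v(x)\le\theta$, then $m\le\frac1{16}$, and $v$ senses a busy channel with probability at most $\frac14$. Suppose instead that $\load_v(x)\ge64\theta$. If some $\varphi_u(\zeta_u)$ equals $1$, then $Y\ge1$ whenever that link transmits. If not, then $m\ge4$, and Chebyshev's inequality gives $\Pr(Y<1)\le m/(m-1)^2<\frac12$. In both cases $v$ senses a busy channel with probability at least $\frac12$. So $O(\Lambda)$ repetitions separate the two possibilities. For $\load^-$, links longer than the current type use $\pi_u=0$.
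\end{proof}

Our protocols use a number of tests polynomial in $n$ and $\Lambda$. For large $b$, errors therefore have a negligible effect on all probabilities and expectations below, and we treat the tests as correct.

The next observation is a form of the active link protection of Bambos, Chen and Pottie \cite{BCP} for iterative power control \cite{FM}. We use it both for powers and for weights.

\begin{lemma}\label{lem:double}
Let $\Phi_v(y)$ be a nondecreasing function of the ratios $y_u/y_v$ that at most doubles when they all double. Start with $y\equiv1$. In each step every link is labelled quiet or loud, where quiet implies $\Phi_v(y)\le K$, and the loud links double $y_v$. If $y$ never exceeds $\Gamma$, then after $\lfloor\log\Gamma\rfloor+1$ steps every link has $\Phi_v(y)\le2K$.
\end{lemma}
\begin{proof}
Each link $v$ is quiet in some step. After the last such step, $\Phi_v\le2K$. In every later step $y_v$ doubles, so no ratio $y_u/y_v$ increases.
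\end{proof}

Put $\bar c(u,v)=\min\{1,c(u,v)/w_v\}$.

\begin{lemma}\label{lem:round}
Let $K\ge1$ be a constant and $\eta=\varepsilon/(128K)$. Given $x\in[0,1]^L$, the links can find in $O(\Lambda^3)$ rounds a set $S$ and powers satisfying \eqref{sinr}, such that
\[
\Pr(v\in S)\ge\eta x_v\Big(1-\frac1{2K}\sum_ux_u\bar c(u,v)\Big)\qquad\text{for every }v.
\]
In particular, if $Q(x)\le K\,w\cdot x$, then $\Ex\,w(S)\ge\frac\eta2\,w\cdot x$.
\end{lemma}
\begin{proof}
Each link joins a set $X$ independently with probability $\eta x_v$. Run $\mathrm{Test}(\one_X,\varepsilon/64)$, and let $S$ consist of the quiet members of $X$. A loud link $v$ has $\sum_{u\in X}\bar c(u,v)>\varepsilon/64$. This event is independent of whether $v\in X$, so Markov's inequality gives the stated probability. Moreover, $S$ satisfies the hypothesis of Lemma~\ref{lem:suff}.

To find powers, apply Lemma~\ref{lem:double} on $S$ with
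\[
\Phi_v(y)=\sum_{u\in S\setminus\{v\}}\frac{y_u}{y_v}\Big(\frac{\ell_u}{d_{uv}}\Big)^\alpha .
\]
This is the ratio of interference to signal under the powers $y_u\ell_u^\alpha$. Scale the signals of Lemma~\ref{lem:suff} and round them up to powers of two. This gives $y^*\in[1,\Gamma]^S$ with $\log\Gamma=O(\Lambda)$ and $\Phi_v(y^*)\le1/(16\beta)$.

One step uses $O(\Lambda)$ rounds for each power of two $a\le\Gamma$. In each of them, a link $u\in S$ listens at its receiver with probability $\frac12$, and otherwise transmits from its sender with power $8\beta y_u\ell_u^\alpha/a$. A link with $y_v=a$ is loud if it senses a busy channel in one of these rounds. This cannot happen if $\Phi_v<1/(8\beta)$. If $\Phi_v\ge1/(4\beta)$, it happens with probability at least $\frac12$ each time $v$ listens, because a random subset of the other links and its complement are equally likely.

If $y\le y^*$ and $y_v=y_v^*$, then $\Phi_v(y)\le\Phi_v(y^*)$ and $v$ is quiet. So $y\le y^*$ throughout. After $O(\Lambda)$ steps, $\Phi_v\le1/(2\beta)$ for all $v\in S$. The powers $(2\beta N+1)y_v\ell_v^\alpha$ then satisfy \eqref{sinr}.
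\end{proof}

\subsection{The game and the protocols}
\begin{proof}[Proof of Theorem~\ref{thm:game}]
Let $Y_t$ be the set of winners in play $t$. Each winner has $\load^-_v(\one_{Y_t})\le64$, so $Q(\one_{Y_t})\le128\,w(Y_t)$. Let $x$ be the average of the vectors $\one_{Y_t}$, let $V=w\cdot x$, and let $O$ be an optimal set. Apply Lemma~\ref{lem:regret}, then Lemma~\ref{lem:main} to each $\one_{Y_t}$, and then concavity of the square root:
\[
\frac{OPT}2\le V+\frac4T\sum_{t=1}^T\sum_{v\in O}w_v\load^-_v(\one_{Y_t})\lesssim V+\sqrt{OPT\cdot V}.
\]
Thus $V=\Omega(OPT)$. Lemma~\ref{lem:test} supplies the labels, and Lemma~\ref{lem:round} extracts the feasible set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
We take the length classes in increasing order, as greedy capacity algorithms do \cite{K11}. Within a class we raise fractional bids multiplicatively, as is usual for parallel packing problems \cite{LN}.

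Start with $x=0$, and let $m=\lceil\log(2n\sqrt W)\rceil$. Each class goes through steps $i=0,\dots,m$. In step $i$, run $\mathrm{Test}(x,1)$ for this class. Its loud links \emph{freeze} for good, and its unfrozen links set $x_v=2^{i-m}$. All classes together take $O(\Lambda^4)$ rounds.

A link that never freezes ends with $x_v=1$. When a link freezes, its load exceeds $1$ and all longer classes still have $x=0$. So in the end $x_v+\load_v^-(x)\ge1$ for every $v$.

Consider the last step in which $x_v$ is raised. Before it, $\load_v(x)\le64$. In that step each coordinate at most doubles or moves from $0$ to $2^{-m}$. So after it, $\load_v(x)\le128+2^{-m}\cdot2n\sqrt W\le129$. Charge each pair of links with positive bids to the one whose last raise comes later, breaking ties arbitrarily. Both bids are final at that time, so $Q(x)\le258\,w\cdot x$.

Summing over an optimal set and applying Lemma~\ref{lem:main} gives $OPT\lesssim w\cdot x+\sqrt{OPT\,(w\cdot x)}$. Hence $w\cdot x=\Omega(OPT)$, and Lemma~\ref{lem:round} finishes the proof.
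\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Here the links choose their own weights. Run the process of Lemma~\ref{lem:double} with $y=w$ and $\Phi_v=\load_v(x)$, taking the labels from $\mathrm{Test}(x,4A)$. The lemma applies: with $r=w_u/w_v$, the ratio $c(u,v)/w_v$ equals $\sqrt rF(u,v)$ plus one of $0$, $\min(r,\sqrt rM(u,v))$ and $\min(1,\sqrt rM(u,v))$.

We must bound the weights. Consider any time and any link with $w_v>1$. Just before its last doubling, $\sum_ux_uc(u,v)$ exceeded $4A\cdot w_v/2$. Costs are nondecreasing in the weights, so this inequality still holds. With Corollary~\ref{cor:region} we get
\[
2A(w\cdot x-n)\le Q(x)\le A\,w\cdot x .
\]
So $w\cdot x\le2n$, and every weight is at most $2nW$. After $O(\Lambda)$ steps, \emph{every} link has $\load_v(x)\le K$, where $K=512A$. From then on, each use of Lemma~\ref{lem:round} includes $v$ with probability at least $\eta x_v/2$.
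\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Suppose first that the links know a power of two $k_0$ with $\chi\le k_0=O(n)$. The constant vector $1/k_0$ lies in $\mathcal R$. The preparation in part (b) therefore yields weights with
\begin{equation}\label{prio}
\sum_uc(u,v)\le Kk_0w_v\qquad\text{for every }v.
\end{equation}
We now use phases of rising access probability, as in \cite{FKV}. Let $U$ be the current set of unscheduled links. For $k=k_0,k_0/2,\dots,1$, phase $k$ fills $C(k+\log n)$ slots, where $C$ is a large constant. Each slot is filled by applying Lemma~\ref{lem:round} to $\one_U/k$.

Put $D_v=\sum_{u\in U}\bar c(u,v)$. We claim that, with high probability, $D_v\le Kk$ for all $v$ at the start of phase $k$. For $k_0$ this follows from \eqref{prio}. Assume it for $k$. Then each slot of the phase takes each link of $U$ with probability at least $\eta/(2k)$.

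Fix $v$, and consider a slot that starts with $D_v>Kk/2$. Let $Y$ and $Z$ be the sums of $\bar c(u,v)$ over $u\in S$ and over the sampled set $X\supseteq S$, respectively. Then $\Ex Y\ge\eta K/4$ and $\Ex Z\le\eta K$. Numbers $a_i\in[0,1]$ satisfy $(\sum a_i-1)^+\le\sum_{i<j}a_ia_j$. As $X$ is sampled independently, $\Ex(Z-1)^+\le(\eta K)^2/2$. Since $\eta K\le\frac14$,
\[
\Ex\min(Y,1)\ge\Ex Y-\Ex(Z-1)^+\ge\eta K/8 .
\]
This holds whatever happened in earlier slots, and the slot lowers $D_v$ by $Y$. By the Chernoff bound for adapted $[0,1]$ variables, $D_v\le Kk/2$ at the end of the phase with high probability. A union bound over links and phases proves the claim.

In the last phase, each slot takes each remaining link with probability at least $\eta/2$, so with high probability none is left. The number of slots is $O(k_0+\log n\cdot\log(2k_0))$.

When $\chi$ is unknown, start with $k_0=\Theta(1+\log n\log\log n)$. Repeat the procedure on the unscheduled links, doubling $k_0$ each time. Every attempt has a fixed length of $O(k_0)$ slots and produces only feasible slots. The first attempt with $k_0\ge\chi$ finishes with high probability.
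\end{proof}

If links may move one at a time, the additive term disappears. Take $k_0<2\chi$ and weights satisfying \eqref{prio}. Let each link choose one of $\lceil2Kk_0/\varepsilon\rceil$ slots and pay its load there. Some slot always offers it load at most $\varepsilon/2$, so by Lemma~\ref{lem:suff} every pure Nash equilibrium is a schedule of length $O(\chi)$. When a link with load above $\varepsilon$ moves to its best slot, the total cost within slots falls by at least $\varepsilon/2$. The weights are polynomial in $n$, so polynomially many such moves reach a feasible schedule.

\subsection{Success/failure feedback alone}
The lower bound allows the links distinct identifiers and shared random bits. As before, they have no knowledge of their positions.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $m=\max\{1,\lfloor\log n/\log(5T^2\log^2n)\rfloor\}$ and $B=5m^2T^2$. Split $n$ positions into clusters $L_1,\dots,L_m$ with $|L_{i+1}|\ge B|L_i|$. Cluster $i$ consists of copies of a unit segment centered at $(i/10,0)$, horizontal for odd $i$ and vertical for even $i$. Each copy is shifted by a tiny generic vector. As $\alpha>1$, taking one link from every $j$th cluster gives a set that is feasible under a large uniform power, when $j$ is a large constant. This set has size $\Omega(m)$.

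In one round, at most two links of a cluster succeed in each direction, because the weakest of three has SINR below $1$. Also, all endpoints of $L_{i+1}$ are at distance less than $1$ from all endpoints of $L_i$. So a link of $L_i$ fails whenever some link of $L_{i+1}$ uses at least as much power.

Assign identifiers to positions uniformly at random, and fix the random bits of the protocol. Let $P_u(t)$ be the power that $u$ would use in round $t$ if it had not yet succeeded. This depends only on its identifier. Suppose $v\in L_i$, with $i<m$, first succeeds in round $t\le T$. Every $u\in L_{i+1}$ with $P_u(t)\ge P_v(t)$ must have succeeded earlier, so there are at most $4T$ such links. By symmetry among the positions in $L_{i+1}\cup\{v\}$, the probability of this is at most $(4T+1)/|L_{i+1}|$.

A union bound over $i$, $v$ and $t$ shows that some link outside $L_m$ succeeds by round $T$ with probability at most $5mT^2/B=1/m$. The expected number of successes in round $T$ is therefore at most $4+4m\cdot\frac1m=8$. Some fixed assignment of identifiers satisfies the same bound.
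\end{proof}

The same argument bounds the average number of successes over the first $T$ rounds. A polynomial convergence time, as in \cite{AM}, is therefore necessary in that model.

\section{Conclusions}
One bit of carrier sensing lets wireless links come within a constant factor of the best centralized use of power control, in any metric space and with polylogarithmic overhead. This holds for weighted capacity, for the whole capacity region, and for scheduling once $\chi\ge\log n\log\log n$. With success/failure feedback alone, a constant factor takes polynomially many rounds.

We have not optimized the constants, which grow exponentially with $\alpha$, and we report no simulations. Our analysis leaves three questions open: whether the additive term in scheduling can be removed with polylogarithmic overhead, whether the dependence of the running time on $\Delta$ is needed, and whether the same guarantees hold under a hard cap on power.

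\end{document}
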